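\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\rot}{\mathrm{rot}}

\begin{document}

\title[Katok's approximation problem in every genus]{Katok's approximation problem on closed surfaces of every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Anatole Katok asked whether a conservative system of low dimension with zero topological entropy is a limit of integrable systems. We prove that on a closed oriented surface of any genus, and in any isotopy class, a non wandering orientation preserving homeomorphism with zero entropy is a uniform limit of integrable diffeomorphisms. As in Bramham's theorem on pseudo-rotations of the disk, each approximation preserves its own area form. The proof combines Brouwer Theory and Nielsen--Thurston Theory. It relies on a structure theorem for the transitive pieces of positive genus.
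\end{abstract}

\maketitle

\section{Introduction}

In this article, $S$ is a closed connected oriented surface and all homeomorphisms preserve the orientation. A homeomorphism $f$ is \emph{non wandering} if every non empty open set meets one of its forward images. This holds when $f$ preserves the area. The property passes to the powers of $f$ and implies that the recurrent points are dense. A $C^\infty$ diffeomorphism of $S$ is \emph{integrable} if it preserves a smooth area form and a smooth function whose critical set is a finite union of points and circles. Our main result is the following.

\begin{theorem}\label{th:main}
Every non wandering homeomorphism of $S$ with zero topological entropy is a uniform limit of integrable diffeomorphisms.
\end{theorem}

This answers, for the $C^0$ topology and with a variable area form, a question of Katok (see \cite{Bra}, \cite{BZ}). Earlier results concern maps with at most one periodic point. Bramham \cite{Bra} used pseudoholomorphic curves to show that a smooth irrational pseudo-rotation of the disk is a uniform limit of periodic diffeomorphisms. Le Calvez gave a finite dimensional version \cite{LeC3}, and had treated the minimal $C^1$ diffeomorphisms of the torus isotopic to the identity \cite{LeC1}. A stronger approximation holds for pseudo-rotations of the annulus with generic rotation number \cite{BZ}. Brandenbursky and Khanevsky \cite{BK} showed that autonomous Hamiltonian diffeomorphisms do not suffice to approximate those of zero entropy.

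On the sphere, conservative maps of zero entropy are organized by invariant annuli. This was proved by Franks and Handel \cite{FH}, with the Homotopical Brouwer Theory created for Handel's fixed point theorem (see \cite{Ha2}, \cite{LeC5}), and extended to homeomorphisms by Le Calvez and Tal \cite{LT1}. In positive genus other pieces appear, such as the minimal components of area preserving flows. Say that a homeomorphism of a surface $S$ of positive genus is \emph{fully transitive} if every non empty invariant open set $W$ is connected and $\pi_1(W)\to\pi_1(S)$ is onto. We will see that every piece of positive genus reduces to this case, and we will prove the following.

\begin{theorem}\label{th:structure}
Let $f$ be a fully transitive homeomorphism with zero entropy whose set $\per(f)$ of periodic points is not empty. There exists $m\geq1$ such that $\per(f)=\fix(f^m)$ and such that $f^m$ is isotopic to the identity relative to this set.
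\end{theorem}

This is a counterpart in positive genus of the theorem on transitive maps of the sphere \cite[Theorem K]{LT1}. Maps whose periods are assumed to be bounded are studied in \cite{LeC4}.

The proof of Theorem \ref{th:main} has two parts. We first close some orbits of $f$ to get an almost dense finite invariant set, relative to which the isotopy class has no pseudo-Anosov component. The useful remark is that a periodic orbit created in a very small disk automatically follows a long prescribed piece of orbit. So we are free to choose the simplest orbit through this disk. We then show that an integrable model of the class can be placed close to $f$.

The known results that we need are recalled in Section 2. Dehn twists are studied in Section 3, and Theorem \ref{th:structure} is proved in Section 4. Section 5 contains a lemma on pseudo-Anosov maps, which is used in Section 6 to close orbits. The integrable model is built in Section 7. Theorem \ref{th:main} is proved in Section 8, and some comments are made in Section 9.

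\section{Brouwer Theory and Nielsen--Thurston Theory}

\subsection{Brouwer Theory}
A homeomorphism of the plane that has a non wandering point has a fixed point. The same is true if it has a closed chain of pairwise disjoint free disks \cite{Fr} (see \cite[Section 2]{LeC5}).

On a non compact surface, \emph{zero entropy} will mean zero entropy on every compact invariant set. This excludes topological horseshoes, and it passes to lifts to covering spaces. Recurrent will mean positively recurrent.

\begin{theorem}[{\cite[Theorem A, Propositions D and F]{LT2}}]\label{th:annulus}
Let $f$ be a homeomorphism of the open annulus, isotopic to the identity, with zero entropy, and let $\tilde f$ be a lift to the universal cover.
\begin{enumerate}
\item Every point $z$ with $\omega(z)\neq\emptyset$ has a rotation number $\rot(z)$, shared by all the points of $\omega(z)$ that have one. If $f$ is non wandering, $\rot$ is continuous on its domain.
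\item If $\rot$ takes two values, one of the ends has a neighborhood whose forward orbit avoids a neighborhood of the other end.
\item If $\tilde f$ has no fixed point, no recurrent point has rotation number $0$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{co:interval}
If moreover $f$ is non wandering and has no fixed point, the rotation numbers of its recurrent points lie in a single interval $(j,j+1)$, $j\in\Z$.
\end{corollary}

\begin{proof}
We follow \cite{Fr}. Take any lift $\tilde f$ and let $T$ generate the covering group. If $V$ is a small disk, there exist $n>0$ and $i$ with $\tilde f^n(V)\cap T^i(V)\neq\emptyset$. These integers $i$ are non zero and have the same sign, otherwise translates of $V$ would form a closed chain of free disks. The sign does not change when $V$ is shrunk, so it is the same everywhere. We conclude with (3).
\end{proof}

\begin{theorem}[{\cite[Theorem M]{LT1}}]\label{th:sphere}
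Let $f$ be a non wandering homeomorphism of the sphere with zero entropy, and $\mathcal A(f)$ the set of maximal invariant open annuli without fixed point. These annuli are pairwise disjoint, and $\omega(z)\subset\fix(f)$ for every $z$ outside their union.
\end{theorem}

\begin{theorem}[\cite{BCL}, \cite{LeC2}]\label{th:foliation}
If a homeomorphism $F$ of $S$ is isotopic to the identity relative to every finite subset of $\fix(F)$, it is so relative to $\fix(F)$. There is then an oriented foliation of $S\setminus\fix(F)$ such that the trajectory of every point under the isotopy is homotopic in $S\setminus\fix(F)$, with fixed ends, to a positively transverse path.
\end{theorem}

\subsection{Nielsen--Thurston Theory}
We refer to \cite{FM} for mapping classes. Let $Y$ be a finite set invariant by $g$. We say that $g$ is \emph{pseudo-periodic relative to $Y$} if a power of $g$ is isotopic relative to $Y$ to a product of Dehn twists along disjoint curves. Equivalently, the normal form has no pseudo-Anosov component. By Thurston's hyperbolization theorem, this depends only on the mapping torus of the complement of $Y$, when this complement is a hyperbolic surface. The property passes to invariant subsets of $Y$.

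\begin{theorem}[\cite{AF}, \cite{Ha1}, \cite{Hall}, \cite{Bo2}]\label{th:NT}
Suppose that the normal form $\varphi$ of $g$ relative to $Y$ has a pseudo-Anosov component.
\begin{enumerate}
\item The entropy of $g$ is positive.
\item Let $o$ be an orbit of $\varphi$ of period $n$, interior to the pseudo-Anosov components and disjoint from $Y$. Then $g$ has an orbit $o'$ of period $n$, and there is a homeomorphism, isotopic to the identity relative to $Y$, that conjugates the class of $\varphi$ relative to $Y\cup o$ to the class of $g$ relative to $Y\cup o'$.
\item The Nielsen class of a point of $o'$ is compact and has non zero index. So $g'^n$ has a fixed point for every $g'$ close to $g$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{le:disk}
Let $g$ be a homeomorphism of a surface $M$ of finite type, other than the sphere, and $O$ an orbit of period $n$. Suppose that a curve of the canonical reduction system relative to $O$ bounds a disk in $M$. Then $g$ has an orbit $O'$ of period less than $n$ such that $O$ is homotopic, in the mapping torus of $M$, to a multiple of $O'$.
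\end{lemma}

\begin{proof}
The disk contains at least two points of $O$, so its isotopy class has a period $n'<n$. A lift of $g^{n'}$ to the universal cover permutes the lifts of $O$ contained in a lift of the disk. Thus it has a periodic point, and so a fixed point.
\end{proof}

The next lemma is a variant of a theorem of Boyland \cite{Bo1}.

\begin{lemma}\label{le:annulus}
Let $g$ be a homeomorphism of the open annulus isotopic to the identity, and $O$ a periodic orbit whose period $n$ is the least one. The class of $g$ relative to $O$ has finite order.
\end{lemma}

\begin{proof}
We may suppose $n\geq2$. Add the two ends as marked points. The reduction curves that separate the ends are ordered, so each would be invariant with points of $O$ on both sides, which is impossible. The other reduction curves are excluded by Lemma \ref{le:disk}.

Suppose that the normal form $\varphi$ is pseudo-Anosov, with $k$ and $k'$ prongs at the ends. The Euler--Poincar\'e formula gives $k+k'\leq n$, so $k<n$. The map $\varphi^k$ has index $1-k\leq0$ at the first end and at most $1$ at the second one. By the Lefschetz formula it has another fixed point, which is not in $O$. Theorem \ref{th:NT} then contradicts the minimality of $n$.
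\end{proof}

\begin{theorem}[\cite{Fri1}, \cite{Fri2}]\label{th:fried}
Consider the suspension flow of a pseudo-Anosov homeomorphism of a compact surface, possibly with boundary. The convex cone spanned in homology by the closed orbits is spanned by finitely many of them, and it is the closure of the cone spanned by the interior ones. A primitive integral cohomology class that is positive on the closed orbits is dual to a connected cross section, whose return map is pseudo-Anosov.
\end{theorem}

\section{Dehn twists and invariant barriers}

We show here that, with zero entropy, orbits cannot travel through a Dehn twist. See \cite{DM} for a related result on the torus. The second step of the proof is modeled on the forcing lemma of \cite{LT1}.

\begin{proposition}\label{pr:barrier}
Let $f$ be a non wandering homeomorphism with zero entropy of a closed hyperbolic surface, isotopic to a product of non trivial powers of Dehn twists along disjoint geodesics. Let $\tilde c\subset\Hh$ be a lift of one of them, $T$ a generator of its stabilizer, and $\tilde f$ a lift of $f$ fixing the ends of $\tilde c$. There is a closed nowhere dense set $Z$, invariant by $T$ and $\tilde f$ and at bounded distance from $\tilde c$, that meets every path joining the two components of $\partial\Hh\setminus\partial\tilde c$.
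\end{proposition}

\begin{proof}
Call \emph{walls} the lifts of the twisting geodesics. They are the edges of a tree, whose vertices are the complementary regions. Let $\Gamma$ be the group of all lifts of powers of $f$, and write $\deg\gamma=n$ if $\gamma$ lifts $f^n$. This group acts on $\Hh\cup\partial\Hh$, and so on the tree.

For each region, there is a lift of $f$ that fixes all its walls. It has a fixed point in $\Hh$, because the index of its Nielsen class is the Euler characteristic of the corresponding subsurface \cite{JG}. For the two regions adjacent to $\tilde c$, these lifts differ by $T^\tau$, where $\tau\neq0$. So Theorem \ref{th:annulus} (2) applies to $\Hh/T$. Let $E^-$ and $E^+$ be the sets of points at distance more than $\rho$ from $\tilde c$, on its left and on its right. For $\rho$ large and a suitable orientation of $\tilde c$, the sets
$$A^+=\bigcup_{n\geq0}\tilde f^n(E^+),\qquad A^-=\bigcup_{n\geq0}\tilde f^{-n}(E^-)$$
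are disjoint. They are open, connected and invariant by $T$. If $\bigcup_{n\in\Z}\tilde f^n(A^+)$ avoids $A^-$, its frontier is the required set $Z$. We suppose that it meets $A^-$ and show that the entropy is positive.

If $w$ is an oriented wall in the orbit of $\tilde c$ and $t\in\Z$, set $A_t^\pm(w)=\gamma(A^\pm)$, where $\gamma\tilde c=w$ and $\deg\gamma=-t$. The sets $A_t^+(w)$ increase with $t$, the sets $A_t^-(w)$ decrease, and $\gamma A^\pm_t(w)=A^\pm_{t-\deg\gamma}(\gamma w)$. We associate to $A_t^+(w)$ the half plane on the right of $w$, and to $A_t^-(w)$ the one on its left. Choose $d$ such that points separated by $d$ walls are at distance more than $2\rho$. We have:

\smallskip
$(*)$ \emph{two of these sets that have the same index $t$ are disjoint if their half planes are separated by $d$ walls.}
\smallskip

\noindent This is clear for $t=0$, and follows in general by equivariance. For $z\in\Hh$, let $v_t(z)$ be a vertex such that $\tilde f^t(z)$ lies in the closure of the region $\tilde f^t v_t(z)$.

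\smallskip
\emph{Step 1: a long connection.} The open set $A_0^-(\tilde c)\cap A^+_n(\tilde c)$ is not empty for some $n$, so it contains a lift $z$ of a recurrent point. We get walls $w_j$ and times $t_j\geq0$, with $t_{j+1}\geq t_j+n$, such that $z\in A^-_{t_j}(w_j)\cap A^+_{t_j+n}(w_j)$. These walls are distinct, because $z\in A^+_{t_j}(w_i)$ for $i<j$.

Take $J$ large and $t=t_J+n$. Then $z\in A_0^-(w_j)\cap A_t^+(w_j)$ for $j\leq J$. The number of walls that meet a ball of radius $\rho$ is bounded. So, with a bounded number of exceptions, these $w_j$ have $v_0(z)$ on their left and $v_t(z)$ on their right. Choose four of them, $w,m,m',w'$, in this order along a segment of the tree and at mutual distances at least $d+3$. We have $A_0^-(w)\cap A^+_t(w')\neq\emptyset$.

\smallskip
\emph{Step 2: crossing connections.} Suppose that $A^-_{s_i}(w_i)\cap A^+_{s'_i}(w'_i)\neq\emptyset$ for $i=1,2$, where $s_1\leq s'_1\leq s_2\leq s'_2$. Suppose also that the four half planes are pairwise separated by $d$ walls, and that those of index $1$ alternate at infinity with those of index $2$. We claim that
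$$A^-_{s_1}(w_1)\cap A^+_{s'_2}(w'_2)\neq\emptyset.$$
Indeed, $A^-_{s_i}(w_i)\cup A^+_{s'_i}(w'_i)$ contains a path joining the two corresponding arcs of $\partial\Hh$, and these two paths meet. The three other intersections are empty by monotonicity and $(*)$. One uses the index $s_1$ for the two sets $A^-$, the index $s'_2$ for the two sets $A^+$, and the index $s_2$ for $A^+_{s'_1}(w'_1)\cap A^-_{s_2}(w_2)$.

\smallskip
\emph{Step 3: using the twist.} Let $a,b$ be the edges that precede and follow $m$ in $[w,w']$, and $a',b'$ those that precede and follow $m'$. The other walls of each region adjacent to $m'$ are ordered along $m'$. Let $T'$ generate the stabilizer of $m'$ in the covering group, and let $f'$ be the lift of $f$ that fixes the walls of the region on its left. We choose $T'$ so that $f'$ acts as $T'^{|\tau|}$ on the walls of the region on its right.

Let $\gamma_0$ be a covering automorphism with $\gamma_0m=m'$. For $L\geq t$ large and even, set
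$$\gamma_i=T'^{\,i+|\tau|L/2}\,f'^{-L}\,\gamma_0,\qquad i=1,2.$$
Then $\gamma_im=m'$, the wall $\gamma_ia$ is ahead of $a'$ in the direction of $T'$, the wall $\gamma_ib$ is behind $b'$, and $\gamma_1b\neq\gamma_2b$.

For a word $\omega\in\{1,2\}^r$, write $\gamma_\omega=\gamma_{\omega_1}\cdots\gamma_{\omega_r}$. We show by induction that $[w,\gamma_\omega w']$ ends with $\gamma_\omega[m,w']$ and that
$$A_0^-(w)\cap A^+_{t+rL}(\gamma_\omega w')\neq\emptyset.$$
The segments $[w,\gamma_\omega w']$ and $\gamma_\omega\gamma_i[w,w']$ have the single edge $\gamma_\omega m'$ in common, and their ends alternate by the choice of $\gamma_i$. The second one carries a connection from time $(r+1)L$ to time $(r+1)L+t$. So Step 2 gives the assertion for the word $\omega i$.

\smallskip
\emph{Step 4: counting.} Set $N=t+rL$ and choose $z_\omega\in A_0^-(w)\cap A_N^+(\gamma_\omega w')$. The segment $\sigma_\omega=[v_0(z_\omega),v_N(z_\omega)]$ contains $[m,\gamma_\omega m']$, with a margin of two edges at each end. By compactness of the surface, its length is at most $CN$, for a constant $C$.

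Fix $\varepsilon$ small and suppose that the projections of $z_\omega$ and $z_{\omega'}$ stay $\varepsilon$-close up to time $N$. There is a covering automorphism $\delta$ such that $z_\omega$ and $\delta z_{\omega'}$ stay $\varepsilon$-close, and so $\delta[m,\gamma_{\omega'}m']\subset\sigma_\omega$. The position of $\delta m$ in $\sigma_\omega$ determines $\delta$, because the stabilizer of two distinct walls is trivial. It then determines $\omega'$, because $\gamma_1b\neq\gamma_2b$. So there are at most $CN$ such words $\omega'$. The entropy is at least $(\log2)/L$, which is a contradiction.
\end{proof}

\section{Fully transitive homeomorphisms}

A fully transitive map $f$ is non wandering, because the orbit of a disk is connected. Its powers are fully transitive. Indeed, let $W$ be a non empty open set invariant by $f^k$. The complement of $\bigcup_{0\leq j<k}f^j(\partial W)$ is a dense invariant open set. It is connected, so it is contained in $W$, and $W$ inherits the two required properties.

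\begin{proof}[Proof of Theorem \ref{th:structure}]
Let $X$ be a non empty finite invariant set. By Theorem \ref{th:NT}, a power $F$ of $f$ is isotopic relative to $X$ to a product of non trivial powers of Dehn twists. The twisting curves are disjoint, and they are essential, non peripheral and non parallel in $S\setminus X$. We will show that there is no such curve.

\smallskip
\emph{Every twisting curve bounds a disk in $S$.} Suppose that a twisting curve $c$ does not. Give $S$ a structure of hyperbolic orbifold, with a cone point of order $3$ at every point of $X$. The components of the complement of the twisting curves have negative orbifold Euler characteristic, so we can take these curves to be geodesic. The map $F$ lifts to a finite characteristic orbifold cover that is a closed surface. The lift is non wandering and has zero entropy. After replacing $F$ by a power, we can apply Proposition \ref{pr:barrier} to a lift $\tilde c$ of $c$.

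The set $Z$ projects onto a compact nowhere dense subset of $S$ that is invariant by $F$. Its complement contains a loop $\ell$, disjoint from $X$, that cannot be homotoped off $c$ in $S$. The class of $\ell$ in the orbifold group is then hyperbolic, with an axis that crosses a lift of $c$. So a lift of $\ell$ meets $Z$, which is a contradiction.

\smallskip
\emph{There is no twisting curve.} By the first step, $F$ has a lift $\tilde F$ to the universal cover $\tilde S$ of $S$ that commutes with the covering group and fixes the lifts of $X$. Suppose that there is a twisting curve, and lift an outermost twisting disk. It contains two lifts $x_1,x_2$ of points of $X$ that do not lie together in a smaller twisting disk. Let $x_3$ be a lift outside the disk. In the annulus $\tilde S\setminus\{x_1\}$, the rotation numbers of $x_2$ and $x_3$ differ by the exponent of the twist. By Theorem \ref{th:annulus} (2), and after replacing $F$ by its inverse if necessary, an open neighborhood of $x_1$ has a bounded forward orbit $\Omega$.

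If $z\in\Omega$ lifts a recurrent point, then $\delta z\in\omega(z)$ for a covering automorphism $\delta$. So $\delta^jz\in\omega(z)$ for all $j\geq1$, which forces $\delta=\mathrm{Id}$. Thus recurrent points are dense in $\Omega$, and $\tilde F(\overline\Omega)=\overline\Omega$. The frontier of $\overline\Omega$ projects onto a compact nowhere dense invariant set. By full transitivity, the complement of this set has a dense and connected preimage in $\tilde S$. This preimage avoids the frontier of $\overline\Omega$, which is absurd.

\smallskip
So the class of $f$ has finite order relative to every non empty finite invariant set. Choose $m$ such that $f^m$ is isotopic to the identity relative to one periodic orbit. Relative to any larger finite invariant set, $f^m$ is isotopic to a homeomorphism of finite order that has a fixed point and is isotopic to the identity on $S$. As the genus is positive, this homeomorphism is the identity. Hence $\per(f)=\fix(f^m)$, and we conclude with Theorem \ref{th:foliation}.
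\end{proof}

\section{A lemma on pseudo-Anosov maps}

\begin{lemma}\label{le:pA}
Let $\Sigma$ be a compact connected surface with $\partial\Sigma\neq\emptyset$ and $\chi(\Sigma)\leq0$. Let $\varphi$ be a homeomorphism of $\Sigma$ that is pseudo-Anosov relative to a finite set $O$ of interior points, and isotopic on $\Sigma$ to a homeomorphism $R$ of finite order. Let $N$ be its mapping torus and $z$ the class of the regular Seifert fiber. If $\chi(\Sigma)<0$, suppose that some $\zeta\in H^1(N,\R)$ vanishes on $z$ and is positive on every interior closed orbit. Then $\varphi$ is pseudo-periodic relative to one of its interior periodic orbits.
\end{lemma}

\begin{proof}
If $\Sigma$ is an annulus, take an interior orbit of least period and use Lemma \ref{le:annulus}. When the boundary circles are exchanged, this orbit is a fixed point by the Lefschetz formula, and the conclusion is trivial. We suppose from now on that $\chi(\Sigma)<0$.

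\smallskip
\emph{Step 1: reduction to $R=\mathrm{Id}$.} A fixed point of a non trivial power of $R$ defines an essential Nielsen class that is not related to the boundary \cite[Lemma 1.1]{Bo2}. It would give an interior closed orbit on which $\zeta$ vanishes. So $R$ generates a free action, and $N=B\times\mathbb S^1$, where $B=\Sigma/R$. If $r$ is the order of $R$, the Nielsen class of $\varphi^r$ that corresponds to $z$ has index $\chi(\Sigma)\neq0$. It has no interior point, so there is a closed orbit homotopic to $z$ on a component of $\partial N$.

Apply Theorem \ref{th:fried} after blowing up $O$, and project to $N$ the finitely many orbits that span the cone. They are of three kinds:
\begin{itemize}
\item interior orbits, on which $\zeta>0$;
\item boundary orbits that are positive multiples of $z$;
\item boundary orbits that project onto a non zero multiple of a boundary circle of $B$, on which $\zeta\geq0$.
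\end{itemize}
The closed orbits on a given boundary torus are parallel, and one torus carries orbits of the second kind. So the circles that occur for the third kind are independent in $H_1(B,\R)$. By perturbing $\zeta$ and rescaling it, we get $\zeta'\in H^1(B,\Z)$ that is positive on the orbits of the first and third kinds.

Choose $\xi_0\in H^1(N,\Z)$ with $\xi_0(z)=1$. For $L$ large, $\xi=\xi_0+L\zeta'$ is dual to a cross section. As $\xi$ vanishes on the meridians of $O$, we obtain a cross section of $N$, whose return map is pseudo-Anosov relative to the trace of $O$. This map is isotopic to the identity, because $z$ is central and $\xi(z)=1$. The conclusion of the lemma depends only on the complement of a closed orbit in $N$, so we may use this new section.

Collapse the boundary circles to marked points. The orbit homotopic to $z$ gives a marked point $x$ whose lifted prongs are fixed by the \emph{identity lift} of $\varphi$, meaning the lift that commutes with the covering group.

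\smallskip
\emph{Step 2: a fan of segments.} Fix a quadrant at $x$ in the flat structure, and let $\lambda$ be the dilatation. Call \emph{rectangle} an isometric immersion of $[0,a]\times[0,b]$ that starts in this quadrant, sends the origin to $x$ and the horizontal lines to unstable leaves, and sends no other point to a singular or marked point. The map $\varphi$ sends rectangles to rectangles. We use the relation between crossing rectangles and fixed points, as in \cite{AFT}.

Periodic points are dense, so some rectangles have a periodic opposite corner $y$. Choose one, $Q$, for which the period $k$ of $y$ is the least, and then the area is the least. The minimum exists: we may suppose $1\leq a/b<\lambda^2$, and only finitely many segments of bounded length join $x$ to a point of period $k$. The prongs of $x$ contain no other periodic point. Hence:

\smallskip
$(**)$ \emph{in $Q$ and in its iterates, only the two ends of the diagonal have period at most $k$.}
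\smallskip

Let $e_0$ be the diagonal from $x$ to $y$, and $e_j=\varphi^j(e_0)$. Each $e_j$ is embedded, being part of a leaf of constant slope issued from $x$. We claim that $e_0,\dots,e_k$ meet only at common ends.

Suppose that $e_0$ and $e_j$, $0<j\leq k$, meet at a point $p$ that is not a common end. Develop $Q$ and $Q'=\varphi^j(Q)$ in the plane around $p$, so that the two immersions agree on $Q\cap Q'$. The diagonals have distinct positive slopes, so they meet only at $p$. By $(**)$, no end of one diagonal lies in the other rectangle. It follows that $Q'$ crosses $Q$ from left to right, and that $Q$ crosses $Q'$ from bottom to top. The affine map $Q\to Q'$ induced by $\varphi^j$ then has a fixed point interior to $Q$. This contradicts $(**)$.

\smallskip
\emph{Step 3: an annulus.} Write $y_j=\varphi^j(y)$ and let $o$ be this orbit. The segments $e_0,\dots,e_k$ leave $x$ in monotone order. For $0\leq j<k$, let $\tau_j$ be the arc from $y_j$ to $y_{j+1}$ that follows $e_j$ and $e_{j+1}$, on the side of the sector that they bound at $x$. These arcs form a simple loop $\gamma$. It is essential in $\Sigma$ because $\zeta(o)>0$. For $j\leq k-2$, the arc $\varphi(\tau_j)$ is isotopic to $\tau_{j+1}$ relative to $o$.

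Let $\psi$ be the time one map of a flow, supported in an annulus $A$ around $\gamma$, that moves every $y_j$ along $\tau_j$. Relative to $o$, the map $\psi^{-1}\varphi$ is isotopic to a map that is the identity on a disk $\Delta\subset A$ containing $o$ and $\tau_0\cup\dots\cup\tau_{k-2}$. By the choice of $x$, its identity lift fixes the lifts of $y_0$. So it is isotopic to the identity relative to $y_0$, and therefore to a power of the twist along $\partial\Delta$ relative to $o$. The class of $\varphi$ relative to $o$ is thus supported in $A$.

If this class is pseudo-periodic, we are done. If not, its restriction to $A$ is pseudo-Anosov, since a single orbit that turns once around $A$ has no reduction curve interior to $A$. By the case of the annulus, the normal form is pseudo-periodic relative to an orbit interior to $A$. Theorem \ref{th:NT} (2) gives an orbit of $\varphi$ with the same property.
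\end{proof}

\section{Closing an orbit}

In this section $f$ is non wandering with zero entropy, $V$ is an open disk without periodic point and $X$ is a finite invariant set. A \emph{closing in $V$} is a pair $(g,O)$, where $g=h\circ f$, the homeomorphism $h$ is supported in a closed disk $D\subset V$, and $O$ is a periodic orbit of $g$ that meets $D$.

If $z$ and $f^n(z)$ lie in a connected open subset of $V$, there is a closing of period $n$ supported in this subset. Indeed, it suffices to push $f^n(z)$ to $z$ along an arc that avoids the intermediate iterates.

\subsection{The sphere}

\begin{proposition}\label{pr:closing-sphere}
Suppose that $S$ is the sphere. There exist an open annulus $B$ disjoint from $X$, an integer $n\geq1$ and a closing $(g,O)$ in $V$, supported in $B$, such that:
\begin{itemize}
\item $B,\dots,f^{n-1}(B)$ are disjoint, $f^n(B)=B$, and $f^n$ has no fixed point in $B$;
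\item the class of $g^n|_B$ relative to $O\cap B$ has finite order.
\end{itemize}
\end{proposition}

\begin{proof}
It suffices to find $B$ with the first property, and a component of $V\cap B$ that returns to itself under $f^n$ in a time not larger than the least period of $f^n|_B$. Indeed, $f^n|_B$ preserves the ends by the Lefschetz formula. After closing this return, an orbit of least period of $g^n|_B$ passes through $D$, and Lemma \ref{le:annulus} applies.

The map $f$ permutes the annuli of $\mathcal A(f^k)$. They contain the recurrent points of $V$, for every $k$. There are two cases.

\smallskip
\emph{First case: for every $k$, the disk $V$ lies in one annulus of $\mathcal A(f^k)$.} The same is then true of the component $W$ of $\bigcup_jf^j(V)$ that contains $V$. So at most two components of $S\setminus W$ contain periodic points. If only one did, its complement would be a periodic disk without periodic point, which is impossible. So exactly two do. Their complement $B$ is an annulus without periodic point, invariant by the return map $f^n$ of $W$.

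Let $0<j<n$. Let $K$ be the component of $S\setminus W$ that contains $f^j(W)$, and $K'$ the component of $S\setminus f^j(W)$ that contains $W$. Both contain periodic points, because $W$ and $f^j(W)$ separate $\per(f)$. As $K\cup K'=S$, we have $B\cap f^j(B)=\emptyset$. Any return of $V$ is suitable.

\smallskip
\emph{Second case: $V$ contains a point $z\in\partial A$, where $A\in\mathcal A(F)$ and $F=f^k$.} Let $K_1\ni z$ and $K_2$ be the components of $S\setminus A$. Each disk $A\cup K_i$ contains a fixed point of $F$. The set $K_1$ contains at least two, otherwise the removal of this point from $A\cup K_1$ would contradict the maximality of $A$. Choose fixed points $a\in K_1$ and $b\in K_2$ with $\omega(z)\neq\{a\}$, and consider the rotation numbers of $F$ in $\mathbb A=S\setminus\{a,b\}$.

We have $\rot(z)\in\Z$, because $\omega(z)\subset\fix(F)$. By Corollary \ref{co:interval}, no recurrent point of $A$ has an integer rotation number. By continuity, $V$ contains four recurrent points with distinct non integer rotation numbers.

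Let $l$ be a large prime. In an annulus of $\mathcal A(F^l)$ that is inessential in $\mathbb A$, the recurrent points have their rotation numbers in $\frac1l\Z$. In an essential one, these numbers lie in an interval $(\frac jl,\frac{j+1}l)$. So our four points lie in essential annuli $A_1,\dots,A_4$, whose intervals have disjoint closures. We number them in their order in $\mathbb A$.

The region $Z$ between $A_1$ and $A_4$ is compact and invariant by $F^l$, so $\rot$ is defined and continuous on $Z$. Take an arc $\alpha\subset V$ from $A_1$ to $A_4$. It has a subarc in $Z$ that meets $A_2$ and $A_3$. On this subarc, $\rot$ takes all the values of an interval $J$ disjoint from the intervals of $A_1$ and $A_4$.

Choose $l'$ such that $F^{l'}$ fixes $X$ and such that $J$ contains the closure of an interval $I=(\frac j{l'},\frac{j+1}{l'})$. Some open subarc of $\alpha\cap Z$ is sent onto $I$ by $\rot$. By Theorem \ref{th:sphere} it lies in one annulus $B\in\mathcal A(F^{l'})$. This annulus is essential, and the rotation numbers of its recurrent points form a dense subset of $I$. It is therefore disjoint from $A_1$ and $A_4$, and separates them. So $\alpha$ contains a line $\beta$ of $B$ that joins its two ends.

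Let $f^n$ be the return map of $B$. It has no fixed point in $B$, because $n$ divides $kl'$. If it has no periodic point, we are done. Otherwise let $y$ be a point of least period $q$. Suppose that $f^{nq}(\beta)\cap\beta=\emptyset$. The lift of $f^{nq}|_B$ that fixes the lifts of $y$ then sends one side of a lift of $\beta$ into itself. So all the recurrent points of $B$ have their rotation numbers on the same side of $\rot(y)\in I$, which is false. Hence the component of $V\cap B$ that contains $\beta$ returns at time $q$.
\end{proof}

\subsection{Positive genus}

\begin{proposition}\label{pr:closing-genus}
Suppose that $f$ is fully transitive and that $\per(f)$ is totally disconnected. There is a closing $(g,O)$ in $V$ such that $g$ is pseudo-periodic relative to $X\cup O$.
\end{proposition}

\begin{proof}[Proof when $\per(f)=\emptyset$]
By the Lefschetz formula $S$ is the torus, and $X=\emptyset$. Take a closing $h_1\circ f$ of period $q$, and an isotopy $(h_t)$ from the identity to $h_1$ supported in $D$. Let $g=h_t\circ f$, where $t>0$ is the first parameter with an orbit of period at most $q$. Let $O$ be an orbit of $g$ of least period $n$. It meets $D$.

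By Lemma \ref{le:disk}, the components of the normal form relative to $O$ are annuli or the whole torus. By Lemma \ref{le:annulus} and Theorem \ref{th:NT}, a pseudo-Anosov annulus would give a smaller period.

Suppose that the normal form is pseudo-Anosov on the torus. The points of $O$ have one prong, otherwise it would be Anosov and $f$ would have a fixed point. By the Euler--Poincar\'e formula, there are between $1$ and $n$ other singular points, so these have period at most $n$. Theorem \ref{th:NT} (3) contradicts the minimality of $t$.
\end{proof}

We suppose now that $\per(f)\neq\emptyset$, and we set $F=f^m$, where $m$ is given by Theorem \ref{th:structure}. The class of a closing has finite order relative to every non empty finite invariant subset of $\per(f)$. So the corresponding mapping torus is a Seifert manifold.

\begin{lemma}\label{le:zeta}
There exist a non empty finite invariant set $X_0$ and a disk $V''\subset V$ such that the following holds for every closing $g$ in $V''$. The periodic orbits of $g$ that meet $D$ have period larger than $m$. Some real cohomology class $\zeta$ of the mapping torus of $g|_{S\setminus X_0}$ is positive on these orbits, and vanishes on the Seifert fiber and on the other periodic orbits.
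\end{lemma}

\begin{proof}
Take the isotopy and the foliation given by Theorem \ref{th:foliation}. Being homotopic to a positively transverse path is an open condition. So, by recurrence, every point of $S\setminus\fix(F)$ lies on a positively transverse loop. We can also choose a disk $V'\subset V$ such that the $f^j(V')$, $0\leq j<m$, are disjoint and have the following property: a trajectory that ends in $f^j(V')$, followed by any path in $f^j(V')$, is homotopic to a positively transverse path. If $z$ and $F^n(z)$, $n>0$, lie in $V'$, we close the trajectory within $V'$ and call the result a \emph{return loop}.

Let us find $X_0$ and $\zeta_0\in H^1(S\setminus X_0,\R)$ such that $\zeta_0$ is non negative on the positively transverse loops and positive on a return loop.

Suppose first that the convex cone spanned by the positively transverse loops is not the whole of $H_1(S,\R)$. Some non zero $\zeta_0\in H^1(S,\R)$ is non negative on it. The orbit of $V'$ under $F$ has a connected preimage in the universal cover, so the return loops generate $\pi_1(S)$. Thus $\zeta_0$ is positive on one of them, and any $X_0$ is suitable.

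Otherwise, every point of $S\setminus\fix(F)$ lies on a finite union of positively transverse loops that is homologous to zero in $S$. A leaf always crosses this union in the same direction, so it crosses it finitely many times, and not at all if it is closed. Therefore every leaf is a proper line of $S\setminus\fix(F)$. As $\fix(F)$ is totally disconnected, each end of a leaf converges to a fixed point. Let $X_0$ contain the ends of one leaf, and let $\zeta_0$ be the intersection number with this leaf. By transitivity of $F$, some return loop crosses it.

Let $z$ and $F^n(z)$ define such a return loop. Take for $V''\subset V'$ a disk around $z$ such that $F^n(V'')\subset V'$ and $f^j(V'')\cap V''=\emptyset$ for $0<j\leq mn$. We have $g^m=P\circ F$, where $P$ is supported in the disks $f^j(D)$, $0\leq j<m$. So $g^m$ is isotopic to the identity relative to $\fix(F)$, and its periodic orbits outside $\fix(F)$ are homotopic to positively transverse loops. The loop of a periodic point of $D$ is the sum of the return loop of $z$ and of a positively transverse loop, so $\zeta_0$ is positive on it.

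The mapping torus of $g^m$ is $(S\setminus X_0)\times\mathbb S^1$, and it covers that of $g$. We take for $\zeta$ the transfer of the pull back of $\zeta_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:closing-genus} when $\per(f)\neq\emptyset$]
We are free to enlarge $X$, so we suppose that $X_0\subset X$. Take a closing $g$ in $V''$, and an orbit $O$ of least period among those that meet $D$. By Lemmas \ref{le:disk} and \ref{le:zeta}, no reduction curve relative to $X\cup O$ bounds a disk in $S\setminus X$. So the components of the normal form are incompressible in $S\setminus X$. Those that avoid $O$ have finite order, and the other ones form a single cycle. If this cycle has finite order, we are done. Suppose that it is pseudo-Anosov.

This cycle has finitely many interior orbits of period at most $m$. By Theorem \ref{th:NT} (2) they correspond to orbits of $g$. These avoid $D$, so they are orbits of $f$. We add them one at a time to $X$. This does not change the pseudo-Anosov map, and the class of $g$ relative to $X$ still has finite order, by Theorem \ref{th:structure}.

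Every remaining interior orbit corresponds to an orbit of $g$ that meets $D$, so $\zeta$ is positive on it. Blow up the points of $X$ and apply Lemma \ref{le:pA} to the return map of a component of the cycle. We get an interior orbit $o$ such that the normal form is pseudo-periodic relative to $X\cup o$. In particular $o\neq O$. The corresponding orbit $o'$ of $g$ meets $D$, and $(g,o')$ is the required closing.
\end{proof}

\section{An adapted integrable model}

Let $\mathcal I$ be the closure of the set of integrable diffeomorphisms in the group of homeomorphisms of $S$. It is invariant by conjugacy, because surface homeomorphisms are uniform limits of diffeomorphisms.

\begin{proposition}\label{pr:model}
Let $\mathcal T$ be a triangulation of $S$ whose set $Y$ of vertices is invariant by a homeomorphism $g$. Suppose that $g$ is pseudo-periodic relative to $Y$. There exists $\psi\in\mathcal I$, equal to $g$ on $Y$, such that for all closed edges $e,e'$,
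$$\psi(e)\cap e'\neq\emptyset\ \Longrightarrow\ g(e)\cap e'\neq\emptyset.$$
\end{proposition}

If the class has finite order, it suffices to realize it by a hyperbolic isometry and to make the edges geodesic. In general we must also open some separatrices in the normal form.

\subsection{The normal form}
Let $\varphi$ be the normal form of $g$. The surface is a union of \emph{pieces} and of annuli $\R/\Z\times[0,1]$. The pieces, punctured at $Y$, are hyperbolic with geodesic boundary, and $\varphi$ permutes them isometrically. On the annuli, $\varphi$ is affine in coordinates $(x,y)$, where $x$ is proportional to the arc length on the boundary. A power $\varphi^m$ is the identity on the pieces and is written $(x,y)\mapsto(x+\tau y,y)$ on each annulus, where $\tau\neq0$ depends on the annulus.

Call \emph{collars} the two outer thirds of each annulus. In a collar, choose the coordinates so that $y=0$ on the adjacent piece, and set $v=\frac\tau m\,y\,\partial_x$. Let $N$ be the union of the pieces and of the collars, and $(\Theta_s)$ the flow of $v$, extended by the identity on the pieces. This flow commutes with $\varphi$, and $R=\varphi\circ\Theta_{-1}$ satisfies $R^m=\mathrm{Id}$ on $N$.

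The universal cover of $S\setminus Y$ is a tree of lifted pieces and strips. Let $\Gamma$ be the group of lifts of powers of $\varphi$. Let $\mathcal E$ be the set of lifts of the edges of the $\varphi^n(\mathcal T)$, $n\in\Z$, seen as pairs of cusps on the circle at infinity. Two pairs are \emph{linked} if they consist of four points that alternate.

Each $e\in\mathcal E$ has a \emph{canonical path}. In every piece that it crosses, this path is the common perpendicular of the boundary lines or cusps by which $e$ enters and leaves. We call such a perpendicular a \emph{bridge}. In every strip, the path is the straight segment that joins the feet of the two bridges.

This construction is $\Gamma$-equivariant. Two distinct bridges meet only if their ends alternate. On a boundary line, the feet are weakly ordered like the cusps to which they lead. So the canonical paths of two unlinked pairs can meet only along common bridges and along the segments that join two common bridges.

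\subsection{Coordinates on the bridges}
Let $\alpha$ be a co-oriented bridge and $\mathcal E(\alpha)$ the countable set of pairs that use it. The cusps beyond each end of $\alpha$ are linearly ordered. This gives a product order on $\mathcal E(\alpha)$, for which unlinked pairs are comparable. A \emph{coordinate} is a strictly increasing function $u:\mathcal E(\alpha)\to\R$. Its sign changes with the co-orientation.

We choose coordinates equivariantly under the covering group. The bridges used by $\mathcal E$ project onto finitely many arcs of $S$, which are permuted by $\varphi$. We distinguish three kinds of cycles.

\smallskip
(a) \emph{The bridges end at a cusp.} We choose any coordinates.

\smallskip
(b) \emph{They do not end at a cusp, and one of them, $\alpha_0$, is not used by $\mathcal T$.} We choose a coordinate on $\alpha_0$ and transport it along the cycle, stopping before the return to $\alpha_0$.

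\smallskip
(c) \emph{They do not end at a cusp, and all are used by $\mathcal T$.} Fix a lift $\alpha$. Let $\gamma\in\Gamma$ be the element that fixes $\alpha$ pointwise and lifts $\varphi^r$, with $r>0$ the least. It is the identity on the piece and equals $\Theta_r$ on the two adjacent collars. So it shifts the cusps beyond each end of $\alpha$, with unbounded orbits, in the direction $\epsilon_\pm\in\{-1,1\}$ of $v$. With the help of fundamental domains, choose strictly increasing functions $u_\pm$ of these cusps such that $u_\pm\circ\gamma=u_\pm+\epsilon_\pm r/2$. Set $u=u_++u_-$.

If $\epsilon_+=-\epsilon_-$, then $u$ is invariant by $\gamma$. This is necessarily the case when some $\gamma'\in\Gamma$ exchanges the ends of $\alpha$, and we then replace $u$ by $u-u\circ\gamma'$. We transport $u$ by $\Gamma$.

If $\epsilon_+=\epsilon_-$, we say that the bridges of the cycle are \emph{channels}, and we co-orient them by $v$. Then $u\circ\gamma=u+r$, and we transport $u$ by the rule $u\circ\varphi=u+1$.

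\subsection{Opening the channels}
A channel is used by all the $\varphi^n(\mathcal T)$. So it is embedded and disjoint from the other bridges. Near a foot $x_0$ of a channel, define on the collar
$$t=\frac{m(x-x_0)}{\tau y}+\text{constant},$$
so that $v=\partial_t$ in the coordinates $(t,y)$. The map $\varphi$ acts on $t$ by translations, whose sum along the cycle is $r$ on both sides. We choose the constants so that $t\circ\varphi=t+1$.

Remove each channel from $S$ and replace it by a segment $[-\infty,+\infty]$, as follows. A point of either collar that tends to the foot converges to the limit of its coordinate $t$. A point of the piece that tends to the channel converges to $+\infty$ or $-\infty$, according to its side. We get a surface $S'$, homeomorphic to $S$ by a map that is the identity outside small disks around the channels. The maps $\varphi$, $\Theta_s$ and $R$ extend continuously, and $\Theta_s$ is the translation by $s$ on the new segments.

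\subsection{Placing the edges}
Let $\eta>0$ be small. We modify the canonical path of each edge $e$ of $\mathcal T$ to get a path $e_\eta$ of $S'$.
\begin{itemize}
\item On a bridge that is not a channel, we move each foot by $\eta u(e)$ in the coordinate $x$, with the sign given by the co-orientation. We keep the ends that are cusps, and we join the new ends by a geodesic.
\item We replace a channel by the arc $\{t=u(e),\ y\leq\eta\}$, drawn in the two collars.
\item In each annulus, we join the ends so obtained by a straight segment.
\end{itemize}
The path $\varphi(e_\eta)$ is obtained by the same rules from the canonical path of $\varphi(e)$. Its parameter on a bridge is $u(\varphi(e))$, except possibly on the bridges of kind (a) and on the bridges $\alpha_0$.

Consider either two distinct lifts of edges of $\mathcal T$, or unlinked lifts of $\varphi(e)$ and $e'$ without common end. In the second case, a common bridge is used by $\mathcal T$ and does not end at a cusp. So, in both cases, the two parameters on a common bridge are distinct and ordered like the pairs.

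Away from the common bridges and the adjacent segments, the canonical paths are disjoint, and they remain so for small $\eta$. Along a common bridge, the modified paths are disjoint. In an adjacent strip, the two straight segments are in the same strict order at both ends, so they are disjoint too. Up to covering automorphisms, there are finitely many pairs to consider, so one value of $\eta$ suits all of them.

Thus the $e_\eta$ are simple and have disjoint interiors. Each is isotopic to $e$, so there is a homeomorphism $k:S'\to S$, in the natural isotopy class relative to $Y$, that sends every $e_\eta$ onto $e$. Set $\psi=k\circ\varphi\circ k^{-1}$. If $\psi(e)$ meets $e'$, then some lifts of $g(e)$ and $e'$ are linked or have a common end. So $g(e)$ meets $e'$.

\subsection{Smoothing}
It remains to prove that $\psi\in\mathcal I$. Let $N'\subset S'$ be the surface obtained from $N$. Let $N_0$ be the union of the collars without their circles $\{y=0\}$, and of the interiors of the new segments. The flow fixes $K=N'\setminus N_0$ pointwise.

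Across a new segment we use the chart $(t,\pm y)$. At its ends we choose any charts, equivariantly under $R$. This is possible because a power of $R$ that fixes such an end is the identity near it. We obtain a smooth structure for which $R$ is smooth, and $v$ is smooth and non zero on $N_0$.

Choose an $R$-invariant area form $\omega$ on $N'$, equal to $\pm dx\wedge dy$ near $\partial N'$. On each collar set $H=\pm y$, with the sign for which the Hamiltonian vector field $X_H$ points like $v$. By definition of a channel, the signs are opposite on the two sides of a new segment. So $H$ is smooth and $R$-invariant on $N_0$, and $v=\lambda X_H$, where $\lambda>0$.

Multiply $\lambda$ by an $R$-invariant cut-off function that vanishes near $K$ and equals $1$ outside a small neighborhood of $K$. This changes the time one map very little. Indeed, it only shortens the orbit segments that come close to $K$, and these are small.

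In the region where the new $\lambda$ vanishes, we modify and extend $H$ to get an $R$-invariant Morse function on $N'$ (see \cite{W}). We then add to $\lambda$ a very small invariant function, supported away from $\partial N'$, to make it positive. The flow of $\lambda X_H$ now commutes with $R$ and preserves $H$ and $\omega/\lambda$.

The composition of its time one map with $R$ equals $\varphi$ near $\partial N'$, and we extend it by $\varphi$. Near $\partial N'$, the function $H$ and the density of $\omega/\lambda$ depend only on $y$. We extend them invariantly to the middle thirds of the annuli as functions of $y$, with finitely many critical circles for $H$. We have obtained an integrable diffeomorphism of $S'$ arbitrarily close to $\varphi$. This proves Proposition \ref{pr:model}.\qed

\section{Proof of Theorem \ref{th:main}}

Let $f$ be a non wandering homeomorphism of $S$ with zero entropy.

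\begin{proposition}\label{pr:dense}
Let $U_1,\dots,U_J$ be disjoint open disks. There exist a homeomorphism $h$ supported in their union, and a finite set $Y$ that meets every $U_j$, such that $g=h\circ f$ preserves $Y$ and is pseudo-periodic relative to it.
\end{proposition}

\begin{proof}
Let $X$ be a finite invariant set that meets every $U_j$ containing a periodic point. We take $X\neq\emptyset$ if $S$ is the sphere.

\smallskip
\emph{Step 1: disks with disjoint orbits.} We consider the remaining $U_j$ one after the other and build a family of disks $V_i$. If $U_j$ meets the orbit of a disk $V_i$ already chosen, we shrink $V_i$ so that an iterate $f^{t_j}(V_i)$ lies in $U_j$. If not, we add $U_j$ to the family, with $t_j=0$. The disks $V_i$ contain no periodic point and have disjoint orbits.

We shrink them so that $f^t(V_i)\cap V_i=\emptyset$ for $0<|t|\leq\max_j|t_j|$. Closings in the different $V_i$ can then be performed independently. Whatever these closings are, their orbits, together with $X$, meet every $U_j$.

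Let $W_i$ be the component of the orbit of $V_i$ that contains $V_i$. It is periodic. We shrink $V_i$ once more so that the genus of $W_i$ is the least possible.

\smallskip
\emph{Step 2: filling.} Let $W'_i$ be the union of $W_i$ and of the disks of $S\setminus X$ bounded by simple loops of $W_i$. It is a periodic open set, incompressible in $S\setminus X$, and so of finite type. If it is a disk, it contains a periodic point, necessarily outside $W_i$, whose orbit we add to $X$. We may therefore suppose that no $W'_i$ is simply connected. The distinct iterates of the $W'_i$ are then pairwise disjoint.

Add to $W'_i$ its finitely many ends. We get a closed surface $S_i$, on which the return map is non wandering. Its entropy is zero, by the variational principle.

\smallskip
\emph{Step 3: closing.} If $S_i$ is a sphere, apply Proposition \ref{pr:closing-sphere}, with the set of ends as finite invariant set. We get a closing and an annulus $B_i\subset W'_i$. If this annulus surrounds a disk of $S\setminus X$, its return map has a fixed point in that disk, outside the iterates of $B_i$. We add the orbit of this point to $X$, so that $B_i$ becomes incompressible. This does not affect the other $W'_j$.

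If $S_i$ has positive genus, set $B_i=W'_i$ and collapse each component of $S_i\setminus W_i$ to a point. By Moore's theorem the quotient $\hat S_i$ is a surface and the quotient map is a limit of homeomorphisms. The induced map has zero entropy, and its periodic points lie in the totally disconnected set $\hat S_i\setminus W_i$.

This map is fully transitive. Indeed, a non empty invariant open set contains a disk of $V_i$. By minimality of the genus, it has a component with the same genus as $\hat S_i$, which therefore carries $\pi_1(\hat S_i)$. The other components form an invariant open set of genus zero, which must be empty. Proposition \ref{pr:closing-genus} gives a closing for which the return map of $B_i$ is pseudo-periodic relative to the new orbit.

\smallskip
\emph{Step 4: gluing.} Let $g$ be obtained by performing all these closings. Let $O$ be the union of their orbits, and $Y=X\cup O$. In each iterate of each $B_i$, choose a compact core that contains its points of $O$. The boundary curves of these cores have periodic isotopy classes in $S\setminus Y$. So a pseudo-Anosov component $\Sigma$ of $g$ relative to $Y$ can be isotoped into a core or off all the cores.

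The first possibility is excluded by Step 3. In the second one, no component of the complement of $\Sigma$ is a disk of $S\setminus X$. Indeed, such a disk would contain a point of $O$, and so a whole core, whereas the cores are essential in $S\setminus X$. Thus $\Sigma$ is a pseudo-Anosov component of $g$ relative to $X$. But $g$ is isotopic to $f$ relative to $X$, which contradicts Theorem \ref{th:NT} (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Fix a Riemannian metric and $\delta>0$. Take a triangulation with very small triangles, and very small disjoint disks $U_j$ around its vertices. Proposition \ref{pr:dense} gives $Y$ and a map $g$ that is $\delta$-close to $f$. Move the vertices within the $U_j$ to points of $Y$. Push the edges off the other points of $Y$, and add these points as vertices by subdividing the triangles. We get a triangulation $\mathcal T$ with vertex set $Y$, whose triangles have diameter less than $\delta$. Let $\psi\in\mathcal I$ be given by Proposition \ref{pr:model}.

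Let $e$ be an edge. The arc $\psi(e)$ contains a vertex, so it meets an edge of every triangle that it meets. This edge meets $g(e)$. Therefore $\psi(e)$ lies in the $\delta$-neighborhood of $g(e)$.

For every triangle $T$, the sets $f(T)$ and $\psi(\partial T)$ thus lie in a common round disk $\Delta$, whose radius tends to $0$ with $\delta$, uniformly in $T$. The interior of $\psi(T)$ contains no vertex, so it does not contain $S\setminus\Delta$. Hence $\psi(T)\subset\Delta$. The distance between $\psi$ and $f$ tends to $0$ with $\delta$, and so $f\in\mathcal I$.
\end{proof}

\section{Further comments about the proof}

\subsection{The decomposition}
The proof of Proposition \ref{pr:dense} gives a picture similar to that of an area preserving flow. An open set without periodic point meets either a periodic annulus whose return map has no fixed point, or a periodic domain of positive genus whose return map is fully transitive once the complementary continua are collapsed. In the second case, either the collapsed surface is a torus without periodic point, or Theorem \ref{th:structure} applies.

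\subsection{What is not proved}
The approximation is only uniform, and we do not claim that an area preserving $f$ is a limit of integrable maps preserving the same area. Our orbits visit prescribed open sets, but we have no control on the frequency of these visits. To keep the area form by this method, one would need a version of Proposition \ref{pr:dense} in which $Y$ carries an invariant measure close to the area. We do not know whether this holds.

\end{document}
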